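\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}[theorem]{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Li}{\operatorname{Li}}

\begin{document}

\begin{abstract}
We give an explicit matrix $A\in\SL_2(\Z[x_1,\ldots,x_6])$ such that $A(R^6)=\SL_2(R)$ for every ring $R$ of $S$-integers in every global field, and we prove that no matrix in four variables does this for the rings of integers of all number fields.
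\end{abstract}

\title{Polynomial Parametrization for $\SL_2$ with Six Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

For a commutative ring $R$, we say that a matrix $A\in\SL_2(\Z[x_1,\ldots,x_n])$ \emph{parametrizes} $\SL_2(R)$, with $n$ parameters, if
$$\SL_2(R)=\{A(r_1,\ldots,r_n)\mid r_i\in R\}.$$
We call $A$ \emph{universal} if it parametrizes $\SL_2(\cO_K)$ for the ring of integers $\cO_K$ of every number field $K$. We write $e_{ij}^r$ for the elementary matrix whose $(i,j)$ entry is $r$.

Answering a question of Skolem, Vaserstein \cite{V} parametrized $\SL_2(\Z)$ with $46$ parameters. If $R$ is a ring of $S$-integers in a number field and $R^\times$ is infinite, elementary matrices are enough. Morgan, Rapinchuk, and Sury \cite{MRS} proved that nine factors suffice, which Cooke and Weinberger \cite{CW} had shown under the Generalized Riemann Hypothesis. For certain localizations of $\Z$, Zannier \cite{Z2} needed only five parameters, and Vsemirnov \cite{Vs} only five elementary factors. Larsen and Nguyen \cite{LN} treated imaginary quadratic fields, with a number of parameters depending on the discriminant, and asked whether the number can be bounded independently of the number field. For global function fields, Nguyen \cite{N} has recently shown that a single matrix works, with an unspecified number of parameters. In the other direction, Zannier \cite{Z1} proved that $\SL_2(\cO_K)$ always requires at least four parameters.

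We show here that one matrix with six parameters works for all rings of $S$-integers in all global fields (Theorem~\ref{main}). This answers the question of Larsen and Nguyen and lowers Vaserstein's $46$ to $6$. We also show that a universal matrix needs at least five parameters (Theorem~\ref{lower}). We do not decide whether five are enough.

As in \cite{CW} and \cite{Vs}, the proof looks for a prime $\pi$ in an arithmetic progression such that a given element is a power of a base $g$ modulo $\pi$. There $g$ is a unit of $R$. Here it is not, and its powers are produced by the second order recurrence which governs the powers of a matrix in \cite{CK}, \cite{V}, and \cite{LN}. We have a choice of many bases, so the method of Gupta and Murty \cite{GM} and Heath-Brown \cite{HB} supplies $\pi$ unconditionally.

We begin with the matrix. In $\Z[x_1,x_2,x_3]$, let
\begin{align*}
h&=x_1^2-x_1x_2x_3+x_2^2, & \gamma&=h(2h-1),\\
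\alpha&=x_1-\gamma x_2, & \alpha'&=x_1-(x_3-\gamma)x_2,\\
\beta&=\gamma^2-\gamma x_3+1, & \kappa&=(2h-1)(x_3-\gamma).
\end{align*}
Since $\gamma(x_3-\gamma)=1-\beta$, we have $\alpha\alpha'+\beta x_2^2=h$ and $\beta+\kappa h=1$. Hence $\kappa\alpha\alpha'+\beta(1+\kappa x_2^2)=1$, and
\begin{equation}
\label{matrix}
A:=e_{21}^{x_6}\begin{pmatrix}\alpha&\beta\\-1-\kappa x_2^2&\kappa\alpha'\end{pmatrix}e_{21}^{x_4}\,e_{12}^{x_5}\,e_{21}^{h}
\end{equation}
belongs to $\SL_2(\Z[x_1,\ldots,x_6])$. Throughout, we write
$$g(X):=X^2(2X^2-1).$$

\begin{prop}
\label{values}
Let $R$ be a commutative ring and $a,b\in R$. Suppose that there exist $w,\pi\in R$ and an integer $n\ge0$ such that
\begin{gather}
\label{progression}
\pi\equiv1\pmod{g(w)},\qquad \pi\equiv b\pmod{a-bw^2},\\
\label{power}
a-bw^2\equiv w\,g(w)^n\pmod{\pi}.
\end{gather}
Then every element of $\SL_2(R)$ with first row $(a,b)$ lies in $A(R^6)$.
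\end{prop}

\begin{proof}
By the first congruence, we can choose $x_3\in R$ with $g(w)^2-g(w)x_3+1=\pi$. At $(x_1,x_2)=(w,0)$ we then have
$$h=w^2,\qquad\gamma=g(w),\qquad\beta=\pi,\qquad\alpha=w.$$
The substitution $(x_1,x_2)\mapsto(x_2,x_2x_3-x_1)$ preserves $h$, and therefore $\gamma$ and $\beta$. It replaces $\alpha$ by $\gamma\alpha+\beta x_2$. After applying it $n$ times, we have $\alpha\equiv a-bw^2\pmod\pi$, by (\ref{power}). Choose $x_4$ with $\alpha+x_4\pi=a-bw^2$ and, using (\ref{progression}), choose $x_5$ with $\pi+x_5(a-bw^2)=b$. The last three factors of (\ref{matrix}) transform the first row as follows:
$$(\alpha,\pi)\mapsto(a-bw^2,\pi)\mapsto(a-bw^2,b)\mapsto(a,b).$$
As $x_6$ varies, we obtain all elements of $\SL_2(R)$ with this first row.
\end{proof}

From now on, $K$ is a global field and $m$ is the number of roots of unity in $K$. For a prime number $\ell$, let $q_\ell$ be the least power of $\ell$ which does not divide $m$. If $y\in K^\times$ is a unit at a prime $\fp$, let $\ind_\fp(y)$ be the index of the subgroup generated by $y$ in the multiplicative group of the residue field. This index divides $m$ if and only if it is divisible by no $q_\ell$. In that case every nonzero $m$th power in the residue field is a power of $y$.

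We need two known results. The first is a special case of Lenstra's theorem on Artin's conjecture, which is unconditional for function fields.

\begin{lem}
\label{lenstra}
(Lenstra, see \cite[\S\S3--4]{L}) Let $K$ have characteristic $p>0$, let $H/K$ be a finite abelian extension, and let $\sigma\in\Gal(H/K)$. Let $y\in K^\times$ be such that, for every prime $\ell\ne p$, the element $y$ is not an $\ell$th power in $K$ and $K(\mu_{q_\ell},y^{1/q_\ell})\not\subseteq H$. Then infinitely many primes $\fp$ of $K$ have Frobenius $\sigma$ and satisfy $\ind_\fp(y)\mid m$.
\end{lem}

The second is a weak form of the abelian case of the Bombieri--Vinogradov theorem of Murty and Petersen, which extends work of Murty and Murty \cite{MM}. It will be essential that the range of moduli depends only on the degree of the base field.

\begin{lem}
\label{BV}
(Murty--Petersen, see \cite{MP}) Let $E/K'$ be an abelian extension of number fields with $[K':\Q]\le d$, and let $\tau\in\Gal(E/K')$. Let $\Pi(X,q)$ be the number of primes of $K'$ with Frobenius $\tau$ whose norm is at most $X$ and is congruent to $1$ modulo $q$. Then for every $C>0$,
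$$\sum_{\substack{q\le X^{1/(d+2)}\\ E\cap\Q(\mu_q)=\Q}}\left|\Pi(X,q)-\frac{\Li(X)}{[E:K']\varphi(q)}\right|\ll_{E,C}\frac{X}{(\log X)^C}.$$
\end{lem}

From this we deduce a substitute for Lemma~\ref{lenstra} in characteristic zero. Large primes are handled by the argument of \cite{GM} and \cite{HB}, and small primes by a Kummer argument of the kind used in \cite{BMS} and \cite{MRS}.

\begin{prop}
\label{artin}
Let $K$ be a number field and $L_0$ a finite set of prime numbers containing $2$. There is an integer $k$, depending only on $K$ and $L_0$, with the following property. Let $L_1\supseteq L_0$ be a finite set of prime numbers, $H/K$ a finite abelian extension, $\sigma\in\Gal(H/K)$, and $g_1,\ldots,g_k\in K^\times$. Assume that:
\begin{itemize}
\item[(i)] every prime number which ramifies in $H$ is in $L_1$, and the $g_i$ are units at all primes not above $L_1$;
\item[(ii)] for $\ell\in L_1\setminus L_0$, we have $\mu_\ell\subset H$, and $\sigma$ acts nontrivially on $\mu_\ell$;
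\item[(iii)] for each $i$ there is a prime $\fq_i$ of $K$, not above $L_0$, such that $\ord_{\fq_i}(g_i)=1$ and $\ord_{\fq_i}(g_j)=0$ for $j<i$.
\end{itemize}
Then infinitely many primes $\fp$ of $K$ have Frobenius $\sigma$ and satisfy $\ind_\fp(g_i)\mid m$ for some $i$.
\end{prop}

\begin{proof}
Put
$$d=[K:\Q]\prod_{\ell\in L_0}q_\ell,\qquad r=3(d+2),\qquad k=r^2.$$
Enlarging $H$ and extending $\sigma$, we may assume $\mu_{q_\ell}\subset H$ for all $\ell\in L_0$. Let $L$ be the set of $\ell\in L_0$ such that $\sigma$ acts trivially on $\mu_{q_\ell}$, and put
$$Q=\prod_{\ell\in L}q_\ell,\quad K'=K(\mu_Q),\quad E_0=K'(g_1^{1/Q},\ldots,g_k^{1/Q}),\quad E=HE_0.$$
Then $[K':\Q]\le d$, and $E$ is Galois over $K$ and abelian over $K'$. Only primes in $L_1$ ramify in $E/\Q$.

We claim that $\sigma$ extends to some $\tau\in\Gal(E/K')$ which moves $g_i^{1/q_\ell}$ for all $i$ and all $\ell\in L$. The $\fq_i$ are unramified in $K'$, so (iii) and Kummer theory give $\Gal(E_0/K')=(\mu_Q)^k$. The group $\Gal(E_0/K)$ acts on this subgroup through the cyclotomic character $\chi$. The greatest common divisor of $Q$ and all the numbers $\chi(\rho)-1$ is $|\mu_Q\cap K|=\gcd(Q,m)$. Thus the commutator subgroup of $\Gal(E_0/K)$ contains all $m$th powers in $(\mu_Q)^k$. These lift to the commutator subgroup of $\Gal(E/K)$, which fixes $H$. They multiply the elements $g_i^{1/q_\ell}$ by arbitrary $\ell$th roots of unity, independently for the different pairs $(i,\ell)$. Any extension of $\sigma$ to $E$ fixes $K'$, and multiplying it by a suitable one of these lifts proves the claim.

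We now sift the numbers $N\fP-1$, where $\fP$ runs over the primes of $K'$ with Frobenius $\tau$ and $N\fP\le X$, by the primes $\ell\notin L_1$ with $\ell<X^{1/r}$. If $q$ has no prime factor in $L_1$, then $E\cap\Q(\mu_q)=\Q$. By Lemma~\ref{BV}, this is therefore a sieve problem of dimension one, with local densities $1/(\ell-1)$ and level of distribution $X^{3/r}$. The lower bound of the linear sieve \cite[Chapters 11--12]{FI} has the expected order of magnitude when the level is the $s$th power of the sifting bound with $s>2$, and here $s=3$. So $\gg X/(\log X)^2$ primes $\fP$ remain. Discarding the $O(X^{1/2})$ primes of degree greater than one, and passing to the primes of $K$ below the others, we obtain $\gg X/(\log X)^2$ primes $\fp$ of $K$, of prime norm $p\le X$, such that:
\begin{itemize}
\item[(a)] $p\notin L_1$, and $\fp$ has Frobenius $\sigma$ in $H$;
\item[(b)] for $\ell\in L$, no $g_i$ is a $q_\ell$th power modulo $\fp$;
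\item[(c)] every prime factor of $p-1$ outside $L_1$ is at least $X^{1/r}$.
\end{itemize}
For $\ell\in L_1\setminus L$, we have $q_\ell\nmid p-1$, by (a), (ii), and the definition of $L$. Together with (b), this gives $q_\ell\nmid\ind_\fp(g_i)$ for all $i$ and all $\ell\in L_1$.

Let $Y=X^{1-1/r}$. Suppose that some $r$ of the $g_i$ generate a group of order at most $Y$ modulo $\fp$. By the pigeonhole principle, $\fp$ divides $\prod g_i^{e_i}-1$, where the product is over these $r$ indices, $|e_i|\le Y^{1/r}$, and the $e_i$ are not all zero. There are $O(Y)$ such numbers. Each is nonzero by (iii) and has logarithmic height $O(Y^{1/r})$, so it has $O(Y^{1/r})$ prime divisors. Hence there are only $O(Y^{1+1/r})=O(X^{1-1/r^2})$ such $\fp$, and we discard them too.

For each remaining $\fp$, a prime $\ell\ge X^{1/r}$ divides $\ind_\fp(g_i)$ for fewer than $r$ values of $i$, and fewer than $r$ such primes divide $p-1$. Since $k=r^2$, there is an $i$ for which $\ind_\fp(g_i)$ has no prime factor $\ge X^{1/r}$. By (c), this index is divisible by no $q_\ell$. Letting $X\to\infty$ completes the proof.
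\end{proof}

Now let $S$ be a nonempty finite set of places of the global field $K$, containing the archimedean places, and let $R$ be the ring of $S$-integers. We identify the primes of $R$ with the places outside $S$. For a nonarchimedean place $v$, we denote by $\cO_v$ and $\fm_v$ the valuation ring of $K_v$ and its maximal ideal. We write $(\ ,\ )_v$ for the Hilbert symbol of order $m$.

Until the end of the proof of Proposition~\ref{exists}, we fix non-units $a,b\in R$ with $aR+bR=R$. It follows that $ab(2a-b)\neq0$. We fix a finite set of places $\Sigma$ containing $S$ and the primes dividing $mab(2a-b)$. If $K$ is a number field, we take $\Sigma$ to consist of all places above $\Sigma_0\cup\{\infty\}$, where $\Sigma_0$ is a finite set of prime numbers which contains $2$ and the primes ramified in $K$. For $w\ne0$, put
$$u(w):=\frac{a-bw^2}{w}.$$
We want $u(w)$ to be an $m$th power modulo $\pi$. By reciprocity, this will be a condition at the places of $\Sigma$. For $v\in\Sigma$, we define $w_v,u_v\in K_v^\times$ and a subgroup $P_v\subseteq K_v^\times$ as follows.
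\begin{itemize}
\item[(I)] If $v\in S$, choose $w_v$ with $\ord_v(bw_v)=1$ if $v$ is nonarchimedean, and $w_v=1$ otherwise. Put $u_v=-bw_v$ and $P_v=K_v^\times$.
\item[(II)] If $v\notin S$ and $v\nmid a$, let $w_v$ be a uniformizer. Put $u_v=u(w_v)$ and $P_v=1+\fm_v^2$.
\item[(III)] If $v\notin S$ and $v\mid a$, choose $w_v\in1+\fm_v$ such that $u(w_v)=\omega(1+\varpi)$, where $\omega$ is a Teichm\"uller representative and $\varpi$ is a uniformizer. Put $u_v=u(w_v)$ and $P_v=\cO_v^\times$.
\end{itemize}
The choice in (III) is possible because $b\in\cO_v^\times$ and $u(1+z)\equiv a-b-bz\pmod{\fm_v^2}$ for $z\in\fm_v$.

We say $w\in R$ is \emph{admissible} if $w\in w_vK_v^{\times m}$ and $u(w)\in u_vK_v^{\times m}$ for all $v\in\Sigma$, and $w\equiv w_v\pmod{\fm_v^2}$ for all $v\in\Sigma\setminus S$.

\begin{lem}
\label{admissible}
Admissible elements exist in every residue class modulo a nonzero ideal of $R$ prime to $\Sigma\setminus S$. If $w$ is admissible, then $a-bw^2$ is nonzero, is a unit at every $v\in\Sigma\setminus S$, and is relatively prime to $g(w)$.
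\end{lem}

\begin{proof}
The groups $K_v^{\times m}$ are open. So the conditions at $v\in\Sigma\setminus S$ hold in a neighborhood of $w_v$. Since $u(w)=-bw(1-a/(bw^2))$, the conditions at $v\in S$ hold for all sufficiently large elements of $w_vK_v^{\times m}$, and these contain balls of arbitrarily large radius. The first assertion now follows from the Chinese remainder theorem, because every nonzero ideal of $R$ is cocompact in $\prod_{v\in S}K_v$.

We have $a-bw^2=wu(w)\ne0$. Modulo $\fm_v$, this element is $a$ in case (II) and $-b$ in case (III), so it is a unit at $v$. Finally, a prime dividing both $a-bw^2$ and $w^2(2w^2-1)$ would divide $a(2a-b)$, and would thus belong to $\Sigma\setminus S$.
\end{proof}

\begin{lem}
\label{local}
There exist $\pi_v\in P_v$ for $v\in\Sigma$, with $\pi_v=-1$ for archimedean $v$, such that
$$\prod_{v\in\Sigma}(u_v,\pi_v)_v=\prod_{v\in\Sigma}(u_vw_v,b)_v.$$
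\end{lem}

\begin{proof}
It is enough to show that the groups $(u_v,P_v)_v$, for nonarchimedean $v\in\Sigma$, generate $\mu_m$. So for each prime $\ell\mid m$ we must find such a $v$ for which the Hilbert symbol of order $\ell$ pairs $u_v$ nontrivially with $P_v$. A nonarchimedean $v\in S$ has this property, since $u_v$ is then a uniformizer. If there is no such place, then $K$ is a number field, and we take a place $v$ above $\ell$. It lies in $\Sigma\setminus S$.

In case (II), $\ord_v(u_v)=-1$, so $u_v$ is not a norm from the unramified extension of degree $\ell$. This extension is generated by the $\ell$th root of an element of $1+(1-\zeta_\ell)^\ell\cO_v$, and this element lies in $P_v$ because $\ell\ge2$. In case (III), $\omega$ is an $\ell$th power and $(1+X)^\ell-(1+\varpi)$ is an Eisenstein polynomial. Hence $K_v(u_v^{1/\ell})/K_v$ is ramified, and its norm group does not contain $P_v=\cO_v^\times$.
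\end{proof}

We fix elements $\pi_v$ as in Lemma~\ref{local}.

\begin{lem}
\label{reciprocity}
Let $w$ be admissible, and let $\pi$ generate a prime $\fp\notin\Sigma$ of $R$. If (\ref{progression}) holds and $\pi\in\pi_vK_v^{\times m}$ for all $v\in\Sigma$, then $w$ is a unit at $\fp$ and $u(w)$ is a nonzero $m$th power modulo $\fp$.
\end{lem}

\begin{proof}
Write $u=u(w)$ and $a'=a-bw^2=uw$. By (\ref{progression}), $w$ and $a'$ are units at $\fp$. We claim that
$$(u,\pi)_v=(a',b)_v\qquad\text{for all }v\notin\Sigma\cup\{\fp\}.$$
At such a place the symbol is tame, and $\pi$, $a$, and $b$ are units. If $v\nmid wa'$, both sides are $1$. If $v\mid w$, then $\pi\in1+\fm_v\subseteq K_v^{\times m}$ and $a'$ is a unit, so again both sides are $1$. If $v\mid a'$, then $w$ is a unit and $\pi/b\in1+\fm_v$, so the two sides agree. This proves the claim.

By admissibility and Lemma~\ref{local}, the products over $\Sigma$ of $(u,\pi)_v$ and of $(a',b)_v$ are also equal. Hilbert reciprocity, applied to both pairs, gives $(u,\pi)_\fp=(a',b)_\fp=1$. As $\pi$ is a uniformizer at $\fp$, this says that $u$ is an $m$th power modulo $\fp$.
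\end{proof}

\begin{prop}
\label{exists}
There exist $w,\pi\in R$ and $n\ge0$ satisfying (\ref{progression}) and (\ref{power}).
\end{prop}

\begin{proof}
We first express the conditions on $\pi$ as a Frobenius condition. Suppose that $w_1,\ldots,w_k$ are admissible, and write $g_i=g(w_i)$ and $a_i=a-bw_i^2$. Assume that the $g_i$ are nonzero and that $\prod g_i$ is relatively prime to $\prod a_i$. Let $\Sigma'\supseteq\Sigma$ be a finite set of places containing the primes which divide $\prod a_ig_i$. For $v\in\Sigma'\setminus\Sigma$, put $\pi_v=1$ if $v\mid\prod g_i$, put $\pi_v=b$ if $v\mid\prod a_i$, and otherwise let $\pi_v$ be any element of $\cO_v^\times$. Let $\xi$ be the id\`ele with components $\pi_v$ at $v\in\Sigma'$ and $1$ elsewhere.

Put $U_v=K_v^{\times m}$ if $v$ is archimedean, or if $K$ is a function field and $v\in S$. Put $U_v=1+\fm_v^N$ for the other $v\in\Sigma'$, where $N$ is a sufficiently large integer, and $U_v=\cO_v^\times$ for $v\notin\Sigma'$. Then $K^\times\prod U_v$ is an open subgroup of finite index in the id\`ele group. Let $H$ be its class field, and let $\sigma\in\Gal(H/K)$ be the image of $\xi^{-1}$ under the Artin map.

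If $\fp\notin\Sigma'$ has Frobenius $\sigma$, then the product of $\xi$ with a uniformizer at $\fp$ lies in $K^\times\prod U_v$. Hence $\fp=\pi R$ for an element $\pi$ with
\begin{equation}
\label{generator}
\pi\in\pi_vU_v\qquad\text{for all }v\in\Sigma'.
\end{equation}
At $v\in\Sigma\setminus S$, each $a_i$ is a unit, while $\ord_v(g_i)$ is $2$ in case (II) and $0$ in case (III). So (\ref{generator}) implies (\ref{progression}) for every $w_i$. By Lemma~\ref{reciprocity}, every $u(w_i)$ is a nonzero $m$th power modulo $\fp$. If moreover $\ind_\fp(g_i)\mid m$, then (\ref{power}) holds for $w=w_i$ and some $n\ge 0$. It therefore suffices to choose the data so that Lemma~\ref{lenstra} or Proposition~\ref{artin} applies.

Suppose $K$ has characteristic $p>0$. We take $k=1$. If $p$ is odd, choose a prime $\fq\notin\Sigma$ modulo which $2$ is a square, and an admissible $w_1$ with $\ord_\fq(2w_1^2-1)=1$. If $p=2$, choose any $\fq\notin\Sigma$ and an admissible $w_1$ with $\ord_\fq(w_1)=1$. In both cases $\ord_\fq(g_1)$ is prime to every $\ell\neq p$. Thus $K(g_1^{1/q_\ell})$ has degree $q_\ell$ over $K$ and is totally ramified at $\fq$. It has the same constant field as $K$, so it does not contain $\mu_{q_\ell}$. It is therefore not normal over $K$, and is not contained in $H$. Lemma~\ref{lenstra} applies with $y=g_1$.

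Suppose now that $K$ is a number field. We must specify $L_0$ before choosing the $w_i$. Put $f(X)=g(X)(a-bX^2)$, and let $w_0$ be admissible. There is a positive integer $M$, with all prime factors in $\Sigma_0$, such that $w_0+M\theta$ is admissible whenever $\theta\in\cO_K$ is positive at the real places and sufficiently large at all archimedean places.

If $K\neq\Q$, fix distinct embeddings $\iota_1,\iota_2\colon K\to\bar\Q$. We can choose such a $\theta$ with $\iota_1\theta-\iota_2\theta$ outside any given finite set. Replacing $w_0$ by $w_0+M\theta$, we may therefore assume that the images of $f(w_0+MX)$ under $\iota_1$ and $\iota_2$ have no common root. They then generate the unit ideal of $\bar\Q[X]$. Hence there is a finite set of primes $L_0\supseteq\Sigma_0$ such that
\begin{equation}
\label{primitive}
f(w_0+Mt)\notin\ell R\qquad\text{for all }t\in\Z\text{ and all primes }\ell\notin L_0.
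\end{equation}
If $K=\Q$, put $c=-\prod\ell^{\ord_\ell(\pi_\ell)}$, where $\ell$ runs over the finite places in $S$. This is a negative unit of $R$, so $c\neq1$ and $c\ne b$. In this case let $L_0$ consist of $\Sigma_0$ and the primes dividing $(c-1)(c-b)$.

Let $k$ be the integer which Proposition~\ref{artin} attaches to $K$ and $L_0$. We choose large positive integers $t_1,\ldots,t_k$ one at a time, so that the elements $w_i=w_0+Mt_i$ are admissible and satisfy the following conditions.
\begin{itemize}
\item[(A)] If a prime number $\ell\notin\Sigma_0$ has a common factor with $f(w_j)$ for some $1\le j<i$, then $t_i\equiv t_j\pmod\ell$ for the least such $j$.
\item[(B)] We have $\ord_{\fq_i}(2w_i^2-1)=1$ for a prime $\fq_i$ above a prime number $\ell_i\notin L_0$ which is relatively prime to $f(w_1)\cdots f(w_{i-1})$.
\end{itemize}
To obtain (B), take $\ell_i$ split completely in $K(\sqrt2)$. Then $R/\fq_i^2=\Z/\ell_i^2\Z$ and $2X^2-1$ has a simple root modulo $\fq_i$, so a congruence on $t_i$ modulo $\ell_i^2$ suffices. Condition (B) ensures $f(w_i)\ne0$. Thus at each step we impose finitely many congruences with pairwise relatively prime moduli.

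By (A), for each $\ell\notin\Sigma_0$, those $w_i$ for which $f(w_i)$ has a common factor with $\ell$ are all congruent modulo $\ell$. A prime outside $\Sigma$ which divides $g_i$ and $a_j$ would therefore divide $g_i$ and $a_i$. By Lemma~\ref{admissible}, it follows that $\prod g_i$ and $\prod a_i$ are relatively prime. Similarly, if $K\neq\Q$ and $\ell\notin L_0$, then (\ref{primitive}) shows that some prime above $\ell$ divides none of the $f(w_i)$; here we use that $\ell$ is unramified in $K$.

Let $L_1$ consist of $L_0$ and the prime numbers having a common factor with $\prod f(w_i)$. Let $\Sigma'$ be the set of places above $L_1\cup\{\infty\}$, and construct $H$ and $\sigma$ as above. For $N$ large, $H$ contains $\mu_\ell$ for all $\ell\in L_1$. Hypotheses (i) and (iii) of Proposition~\ref{artin} hold, and it remains to arrange (ii). Let $\ell\in L_1\setminus L_0$.

If $K\neq\Q$, there is a place $v$ above $\ell$ at which $\pi_v\in\cO_v^\times$ is still at our disposal. Varying it multiplies $\sigma$ by an arbitrary element of the inertia group at $v$. This group acts nontrivially on $\mu_\ell$, since $\ell$ is odd and unramified in $K$, and trivially on $\mu_{\ell'}$ for $\ell'\neq\ell$. So we can make $\sigma$ nontrivial on all the required $\mu_\ell$ at once.

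If $K=\Q$, let $p\notin L_1$ be a prime with Frobenius $\sigma$. The generator $\pi$ in (\ref{generator}) is then $cp$. It is congruent to $1$ or $b$ modulo $\ell$, whereas $c$ is congruent to neither. Hence $p\not\equiv1\pmod\ell$, which means that $\sigma$ is nontrivial on $\mu_\ell$.
\end{proof}

\begin{thm}
\label{main}
Let $K$ be a global field, $S$ a nonempty finite set of places containing the archimedean ones, and $R$ the ring of $S$-integers. Then the matrix $A\in\SL_2(\Z[x_1,\ldots,x_6])$ defined by (\ref{matrix}) satisfies $A(R^6)=\SL_2(R)$. In particular, $A$ is universal.
\end{thm}

\begin{proof}
Let $(a,b)$ be the first row of an element of $\SL_2(R)$. We verify the hypothesis of Proposition~\ref{values}. If $a$ is a unit, take $(w,\pi,n)=(0,1,1)$. If $b$ is a unit, take $(w,\pi,n)=(1,b,1)$. Otherwise, apply Proposition~\ref{exists}.
\end{proof}

We turn to the lower bound. The obstruction is the quadratic residue symbol, which Kubota \cite{Ku} showed to be a character of a congruence subgroup. We use it in the following form.

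\begin{lem}
\label{Ktheory}
\begin{itemize}
\item[(i)] (Bass--Milnor--Serre \cite{BMS}) If $K$ is a totally imaginary number field, then $SK_1(\cO_K,4\cO_K)$ has order $2$. For every $N\ge2$, its nontrivial element is represented by a matrix in $\SL_2(\cO_K)$ congruent to $I$ modulo $2^N$.
\item[(ii)] (\cite{BHS}, \cite{BMS}) For every number field $F$, the group $SK_1(\cO_F[x_1,\ldots,x_n])$ is trivial.
\item[(iii)] (Milnor \cite[\S6]{Mi}) For an ideal $J$ of a ring $P$, there is an exact sequence $K_2(P/J)\xrightarrow{\partial}K_1(P,J)\to K_1(P)$, functorial in the pair $(P,J)$.
\item[(iv)] (Dennis--Stein \cite{DS}) The map $K_2(\cO_v)\to K_2(K_v)$ is injective, with cokernel $(\cO_v/\fm_v)^\times$.
\end{itemize}
\end{lem}

\begin{thm}
\label{lower}
Let $F$ be a number field, and let $B_1,\ldots,B_r$ be elements of $\SL_2(\cO_F[x_1,\ldots,x_4])$. There is a finite extension $F'/F$ such that
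$$B_1(\cO_K^4)\cup\cdots\cup B_r(\cO_K^4)\neq\SL_2(\cO_K)$$
for every number field $K\supseteq F'$. In particular, a universal matrix has at least five parameters.
\end{thm}

\begin{proof}
Over a dense open subset of the threefold $\SL_2$, the fibers of all the morphisms $B_j\colon\mathbb A^4_F\to\SL_2$ are empty or have dimension at most $1$. This subset contains a point of $\SL_2(\Z)$. Multiplying each $B_j$ by the inverse of that point, we may assume that the point is $I$.

Let $B$ be one of the $B_j$. Let $P=\cO_F[x_1,\ldots,x_4]$, and let $J$ be the ideal generated by the entries of $B-I$. By parts (ii) and (iii) of Lemma~\ref{Ktheory}, the class of $B$ in $K_1(P,J)$ is $\partial z$ for some $z\in K_2(P/J)$. If $y$ is a solution of $B(y)=I$ in an $\cO_F$-algebra $D$, we write $z(y)\in K_2(D)$ for the image of $z$.

We claim that there is a finite extension $F'/F$ such that $z(y)$ is a square in $K_2(D)$ for every field $D\supseteq F'$ and every solution $y\in D^4$. Let $T$ be the reduced ring of $(P/J)\otimes_{\cO_F}\bar\Q$. We may assume $T\ne0$. Its total ring of fractions is a finite product of fields of transcendence degree at most $1$ over $\bar\Q$. In such a field, every equation $sX^2+tY^2=1$ with $st\neq0$ is solvable, by Tsen's theorem. By the Steinberg relation, every symbol $\{s,t\}$ is then a square, and hence so is every element of $K_2$. Since $K_2$ commutes with finite products and filtered colimits, $z$ becomes a square in $K_2(T[1/\phi])$ for some non-zero-divisor $\phi\in T$. The function $\phi$ has finitely many zeros $y$ on $\operatorname{Spec}T$, and at each of them $z(y)$ is a square in $K_2(\bar\Q)$. The function $\phi$, its zeros, and these finitely many relations in $K_2$ all descend to some number field $F'$. This proves the claim. We enlarge $F'$ so that it contains $\sqrt{-1}$ and works for all $B_j$.

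Let $K\supseteq F'$ be a number field and $v$ a place of $K$ above $2$. Put
$$Z_v=\{y\in\cO_v^4\mid B(y)=I\}.$$
For $y\in Z_v$, the element $z(y)\in K_2(\cO_v)$ becomes a square in $K_2(K_v)$. Since $(\cO_v/\fm_v)^\times$ has odd order, part (iv) of Lemma~\ref{Ktheory} shows that it is already a square in $K_2(\cO_v)$.

The compact sets $\{y\in\cO_v^4\mid B(y)\equiv I\pmod{2^N}\}$ decrease to $Z_v$. So we can choose $N\ge2$, the same for all $v\mid2$ and all $B_j$, for which they lie in the open set $Z_v+4\cO_v^4$. Suppose that $y\in\cO_K^4$ and $B(y)\equiv I\pmod{2^N}$, and let $\bar y$ be the reduction of $y$ modulo $4$. For each $v\mid2$, the point $y$ is congruent modulo $4$ to a point of $Z_v$. Hence $z(\bar y)$ is a square in
$$K_2(\cO_K/4\cO_K)=\prod_{v\mid2}K_2(\cO_v/4\cO_v).$$
Evaluation at $y$ is a map of pairs $(P,J)\to(\cO_K,4\cO_K)$, so the class of $B(y)$ is $\partial z(\bar y)$. As $\partial$ takes values in the group $SK_1(\cO_K,4\cO_K)$ of order $2$, this class is trivial. The matrix provided by part (i) of Lemma~\ref{Ktheory} is therefore a value of no $B_j$.
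\end{proof}

\begin{rmk}
Because $A$ does not depend on the ring, Theorem~\ref{main} passes to directed unions. Thus $A$ parametrizes $\SL_2(R)$ for every integrally closed subring $R$ of $\bar\Q$, including those of infinite degree. The first row of $A$ does not involve $x_6$, so over all these rings the pairs generating the unit ideal are parametrized with five parameters.

By Theorems~\ref{main} and~\ref{lower}, the least number of parameters of a universal matrix is $5$ or $6$. The proof of Theorem~\ref{lower} does not extend to five parameters, since the general fiber is then a surface and Tsen's theorem no longer applies. Nor does it give information about one ring fixed in advance. For a given $\cO_K$, and in particular for $\Z$, Theorem~\ref{main} and Zannier's bound \cite{Z1} show that the least number of parameters is $4$, $5$, or $6$.
\end{rmk}

\end{document}
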